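\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathcal T}
\newcommand{\Ta}{\mathrm T}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\prot}{\mathbin{\hat\otimes_\pi}}
\newcommand{\opt}[1]{\langle #1\rangle}
\DeclareMathOperator{\HA}{HA}
\DeclareMathOperator{\HL}{HL}
\DeclareMathOperator{\HE}{HE}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

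\title{The bivariant Chern-Connes character and excision\\ in analytic cyclic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This article has two main results. We construct a Chern-Connes character from Kasparov's bivariant K-theory to bivariant \emph{analytic} cyclic cohomology, for all separable C*-algebras. And we prove excision in entire cyclic cohomology for a large class of extensions without a bounded linear section. These results extend the two main theorems of Meyer's thesis \cite{M99}.

Let $\HA^*(A;B)$ denote the bivariant analytic cyclic cohomology of two Banach algebras with the precompact bornology. Meyer defines a character $K^*(A)\to\HA^*(A)=\HA^*(A;\C)$ for separable C*-algebras. In \cite[\S3.4]{M99} he expresses the hope that $\HA^*(A)$ is invariant under continuous homotopies and C*-stable, and the expectation that a bivariant character does \emph{not} exist. We prove both properties, even in the bivariant theory (Theorems \ref{homotopy} and~\ref{stable}). As a result, and contrary to that expectation, there is a character
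\[
\ch\colon \KK_*(A,B)\longrightarrow \HA^*(A;B).
\]
It is a functor on the Kasparov category and restricts to Meyer's character for $B=\C$ (Theorem~\ref{character}). Neither nuclearity nor any approximation property is required.

So far, such a character was available in Puschnigg's asymptotic and local cyclic theories \cite{P96,P03}; see also \cite{M07,V07} and, for bornological algebras, the recent work \cite{DM26}. A class in the local theory $\HL^*(A;B)$ is a morphism in a localised category. It consists of chain maps on pieces of the analytic complex that are compatible only up to homotopy. A class in $\HA^*(A;B)$ is a single bounded chain map. There is a natural map $\HA\to\HL$, and our character lifts Puschnigg's along it.

The relation between the two theories in cohomology has remained unclear. Even for the group C*-algebra of the circle, \cite{M02} only obtains that $\HA^*(A)\to\HL^*(A)$ is surjective. We show that
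\[
\HA^*(A;B)\cong\HL^*(A;B)
\]
for every Banach algebra $B$ if $A$ is separable and has the bounded approximation property, for instance, if $A$ is a separable nuclear C*-algebra (Theorem~\ref{compare}). This computes $\HA^*(A;B)$ for C*-algebras that satisfy the Universal Coefficient Theorem.

The method grows out of the cut-off in \cite[\S3.4]{M99}. There a Fredholm module is approximated better and better as the degree $N$ of the input form increases. In the bivariant case the output is a form as well, say of degree $M$, and the $j$th approximation costs a factor $R_j^M$ with $R_j\to\infty$. No cut-off in $N$ alone can absorb this factor. The new idea is to let the approximation depend on the \emph{ratio} $N/M$. Where this ratio is bounded, a loss that is exponential in $N$ is also exponential in $M$, and is therefore harmless. Where the ratio is large, we gain a factor $2^{-N}$ by enlarging the compact set in the source, and this outweighs $R_j^M$. Section~\ref{sec:cut} turns this into a Gluing Theorem. Its use in Section~\ref{sec:approx} follows the pattern that Puschnigg \cite{P96,P03} and Meyer \cite{M07} developed for their theories: smooth subalgebras are treated by almost multiplicative retractions, and homotopy invariance and stability follow.

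The excision theorem of \cite{M99,M01}, and that of Puschnigg \cite{P01}, require a bounded linear section. Known refinements ask for linear sections on Banach space pieces \cite{M07,M09}, which gives nothing new for a Banach algebra with its bounded bornology. For extensions that are merely \emph{pure}, excision in Hochschild and cyclic homology is known if the ideal is H-unital \cite{W89,L96,M09}. Meyer asks in \cite[\S7]{M09} whether purity alone suffices in the periodic theory. In Section~\ref{sec:exc} we prove that it does for Banach algebras, and that it also suffices for Connes's entire cyclic cohomology \cite{C88}. This covers every extension of C*-algebras. The hypothesis cannot simply be dropped: we give a square-zero extension of commutative Banach algebras for which excision fails.

Some questions remain open. We do not know whether $\HA=\HL$ without any approximation hypothesis on $A$. Our excision theorem concerns the bounded bornology and is not bivariant. In particular, we do not show that $\ch$ factors through E-theory.

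\section{Preparations}
\label{sec:prep}

We use the terminology of \cite{M99}. Except in Section~\ref{sec:exc}, Banach algebras carry the precompact bornology unless we say otherwise. The bornological tensor product of two such algebras is their projective tensor product with the precompact bornology \cite[\S2.2.3]{M99}. In a Banach algebra, the letters $S,T$ denote compact disks. We write $\|Y\|=\sup_{y\in Y}\|y\|$ and $Y^\infty=\bigcup_{\ell\ge1}Y^\ell$. We let $\opt Y=Y\cup\{1\}$, where $1$ is an adjoined unit.

\subsection{The analytic complex}

Let $A$ be a complete bornological algebra. The X-complex of the tensor algebra $\Ta A$ is $\Omega A=\bigoplus_N\Omega^NA$. The X-complex of the analytic tensor algebra $\TT A$ is its completion $\Omega_\an A$; see \cite{CQ95} and \cite[\S3.2.6]{M99}. The boundary $\partial$ is bounded and changes degrees by $\pm1$. By definition, $\HA^*(A;B)$ is the homology of the complex $\Hom(X(\TT A),X(\TT B))$ of bounded linear maps. A bounded homomorphism $\alpha$ induces a chain map $X(\TT\alpha)$ that preserves the degree of forms. We denote its class by $[\alpha]$.

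Let $\Omega^N(Y)$ be the set of monomials $a_0\,da_1\dots da_N$ and, for $N\ge1$, $da_1\dots da_N$, with all entries $a_i$ in $Y$. Let $\Omega(Y)=\bigcup_N\Omega^N(Y)$. For a small set $Z$, let $Z^\heartsuit$ consist of all sums $\sum\lambda_iz_i$ with $z_i\in Z$ and $\sum|\lambda_i|\le1$. We abbreviate
\[
[T]:=\Omega(T)^\heartsuit\subset\Omega_\an A .
\]
A subset of $\Omega_\an A$ is small iff it lies in $[T]$ for a small disk $T$. Let $Q_N$ be the projection onto $\Omega^NA$, let $Q_{<m}=\sum_{N<m}Q_N$, and let $Q_{\ge m}=\id-Q_{<m}$. A monomial of degree $N$ has at least $\max(N,1)$ and at most $N+1$ entries. Hence
\begin{equation}\label{scale}
\begin{aligned}
\lambda^{N+1}\Omega^N(T)&\subset\Omega^N(\lambda T),&
\lambda^{m}Q_{<m}[T]&\subset[\lambda T]&&\text{if }0<\lambda\le1,\\
\lambda^{N}\Omega^N(T)&\subset\Omega^N(\lambda T),&
\lambda^{\max(m,1)}Q_{\ge m}[T]&\subset[\lambda T]&&\text{if }\lambda\ge1 .
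\end{aligned}
\end{equation}

An \emph{operator} is a linear map $u\colon\Omega A\to\Omega_\an B$ that is bounded on each $\Omega^NA$. We call it \emph{bounded on $S$} iff $u(\Omega(S))$ is small. It extends to a bounded map on $\Omega_\an A$ iff it is bounded on every $S$. For each $S$ there is $S'$ such that the graded commutator $[\partial,u]$ is bounded on $S$ whenever $u$ is bounded on $S'$.

\subsection{Homotopies and linear maps}

Let $I$ be the algebra of absolutely continuous functions on $[0,1]$ with the norm $\|f\|_\infty+\|f'\|_1$, and let $V$ be its unit ball. Let $B_I:=I\hot B$, where $I$ has the \emph{bounded} bornology. Meyer's proof of homotopy invariance, applied with the standard connection on a tensor algebra, yields a bounded map
\[
H\colon X(\TT B_I)\to X(\TT B),\qquad [\partial,H]=X(\TT\ev_1)-X(\TT\ev_0),
\]
that is natural in the complete bornological algebra $B$ \cite[\S\S3.2.3, 4.3, A.4]{M99}. For a Banach algebra $B$, let $\AC(B):=I\prot B$, with the precompact bornology. This is the algebra of primitives of integrable $B$-valued functions, and its norm is equivalent to $\|f\|_\infty+\|f'\|_1$. It maps boundedly to $B_I$. Therefore
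\begin{equation}\label{ac}
[\ev_0]=[\ev_1]\quad\text{in }\HA^0(\AC(B);B).
\end{equation}

A bounded linear map $\phi\colon A\to B$ induces a homomorphism $\Ta\phi\colon\Ta A\to\Ta B$ and thus a chain map $X(\Ta\phi)\colon\Omega A\to\Omega B$. Its growth depends on the curvature $\omega_\phi(a,b)=\phi(ab)-\phi(a)\phi(b)$. We need the following two estimates, which are proved in Appendix~\ref{app}.

\begin{lemma}\label{linear}
Let $\phi\colon A\to B$ be a bounded linear map between complete bornological algebras. Let $S\subset A$ be small and let $W=5\,\omega_\phi(S,S)$. If $T\subset B$ is a small disk with $\opt{\phi(S)}\cdot\opt{W^\infty}\cdot\opt{\phi(S)}\subset\opt T$, then $X(\Ta\phi)(\Omega(S))\subset[36T]$.
\end{lemma}

\begin{lemma}\label{uniform}
For each $r>0$ there is $\rho(r)>0$ with the following property. Let $T$ be a compact disk in a Banach algebra $B$ with $\|T\|\le r$, and let $T'$ be the closed disked hull of $(T/2r)^\infty$. Then $T'$ is compact, $\|T'\|\le1$, and
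\[
H\bigl([(V\otimes T)^\heartsuit]\bigr)\subset[\rho(r)T'].
\]
\end{lemma}

\section{Cut-offs in two variables}
\label{sec:cut}

In this section $A$ and $B$ are Banach algebras. We are given a sequence of mutually homotopic chain maps, none of which need be bounded, although each compact set is eventually treated well. We glue them to a bounded chain map.

\begin{definition}\label{controlled}
A sequence $k=(k_j)_{j\ge0}$ of operators $\Omega A\to\Omega_\an B$ is \emph{controlled} iff it satisfies the following two conditions.
\begin{itemize}
\item[(C1)] For all $j$ and $S$ there are $c\ge1$ and $T$ such that $k_j(\Omega^N(S))\subset c^{N+1}[T]$ for all $N$.
\item[(C2)] There are constants $R_j\ge1$ such that, for each $S$ and all sufficiently large $j$, we have $k_j(\Omega(S))\subset[T_j]$ for some compact disk $T_j$ with $\|T_j\|\le R_j$.
\end{itemize}
A \emph{cut-off sequence} for $k$ is a sequence of integers $L_j\ge2j+1+\log_2R_j$.
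\end{definition}

The disks $T_j$ may depend on $S$, but the constants $R_j$ may not. Given a cut-off sequence, we define the operator $\chi_jk_j$ by
\[
\chi_jk_j:=Q_{<m}\circ k_j\quad\text{on }\Omega^NA,\qquad\text{where } m=\lfloor N/L_j\rfloor .
\]
It vanishes on $\Omega^NA$ if $L_j>N$. Hence the following operators are well-defined:
\begin{equation}\label{w}
w_J(k):=\sum_{j\ge0}\chi_jk_j-\sum_{j<J}k_j
=\sum_{j\ge J}\chi_jk_j-\sum_{j<J}(k_j-\chi_jk_j).
\end{equation}

\begin{lemma}[Cut-off Lemma]\label{cut}
Let $k$ be controlled. For each $S$, the operator $w_J(k)$ is bounded on $S$ for all sufficiently large $J$. More precisely, it suffices that $J\ge1$ and that the estimate in \textup{(C2)} holds for $2S$ and all $j\ge J$.
\end{lemma}

\begin{proof}
Fix any $j$, choose $c$ and $T$ as in (C1), and let $m=\lfloor N/L_j\rfloor$. Then $N+1\le L_j(m+1)\le2L_j\max(m,1)$. By \eqref{scale},
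\[
(k_j-\chi_jk_j)(\Omega^N(S))\subset c^{N+1}Q_{\ge m}[T]\subset[c^{2L_j}T].
\]
The last set does not depend on $N$. So the finite sum on the right of \eqref{w} is bounded on $S$.

Now let $j\ge J$, and choose $T_j$ with $k_j(\Omega(2S))\subset[T_j]$ and $\|T_j\|\le R_j$. Then $k_j(\Omega^N(S))\subset2^{-N}[T_j]$. If $m=0$, then $\chi_jk_j$ vanishes on $\Omega^NA$. If $m\ge1$, then $2^{-N}\le2^{-L_jm}\le2^{-j}(2^{j-L_j})^m$. Thus \eqref{scale} gives
\[
\chi_jk_j(\Omega(S))\subset2^{-j}\,[2^{j-L_j}T_j].
\]
The compact sets $2^{j-L_j}T_j$ have norm at most $2^{-j}$. Hence they all lie in one compact disk $T$. Since $\sum_{j\ge J}2^{-j}\le1$, the operator $\sum_{j\ge J}\chi_jk_j$ maps $\Omega(S)$ into $[T]$.
\end{proof}

\begin{definition}
A \emph{gluing datum} $(g,k)$ consists of a sequence of even operators $g_j$ with $[\partial,g_j]=0$ and a controlled sequence of odd operators $k_j$ with
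\[
g_{j+1}-g_j=[\partial,k_j].
\]
We also require that, for each $S$, the operator $g_j$ is bounded on $S$ for all sufficiently large $j$.
\end{definition}

\begin{theorem}[Gluing Theorem]\label{glue}
Let $(g,k)$ be a gluing datum. Then
\[
F:=g_0+\Bigl[\partial,\sum_{j\ge0}\chi_jk_j\Bigr]
\]
extends to a bounded chain map $X(\TT A)\to X(\TT B)$. Its class in $\HA^0(A;B)$ does not depend on the cut-off sequence. For every $J$ we have
\begin{equation}\label{Fw}
F=g_J+[\partial,w_J(k)].
\end{equation}
\end{theorem}

\begin{proof}
Evidently $[\partial,F]=0$. Equation \eqref{Fw} follows from $g_J-g_0=\sum_{j<J}[\partial,k_j]$. Given $S$, both summands in \eqref{Fw} are bounded on $S$ for large $J$ by Lemma~\ref{cut}. Since $F$ does not depend on $J$, it is bounded on every $S$.

Denote the objects belonging to a second cut-off sequence by primes. Then $F-F'=[\partial,h]$ with $h=\sum_j(\chi_jk_j-\chi_j'k_j)$. As $h=w_J(k)-w_J'(k)$ for every $J$, it is bounded on every $S$ as well.
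\end{proof}

\section{Homotopy invariance and stability}
\label{sec:approx}

We first associate analytic classes to certain sequences of linear maps. Then we use them to invert the inclusions of smooth subalgebras.

\subsection{Approximate homomorphisms}

For a sequence $\phi=(\phi_j)_{j\ge0}$ of bounded linear maps $A\to B$ between Banach algebras, let
\[
W_j(S):=\bigl\{\phi_\mu(ab)-\phi_\mu(a)\phi_\nu(b)\bigm| a,b\in S,\ \mu,\nu\in\{j,j+1\}\bigr\}.
\]
This set is compact, and $W_j(\lambda S)=\lambda^2W_j(S)$.

\begin{definition}
We call $\phi$ an \emph{approximate homomorphism} iff there are constants $K_j\ge1$ such that, for each $S$, we have $\|W_j(S)^\infty\|\le K_j$ for all sufficiently large $j$.
\end{definition}

No bound on $\|\phi_j\|$ or $K_j$ is imposed. The condition holds with $K_j=1$ if $\|W_j(S)\|\to0$ for all $S$. By the Banach--Steinhaus Theorem, this happens whenever $\phi_j$ converges pointwise to a homomorphism.

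Let $t_0=1-t$ and $t_1=t$ in $I$. Define $\Phi_j\colon A\to B_I$ by $\Phi_j=t_0\otimes\phi_j+t_1\otimes\phi_{j+1}$, and put
\begin{equation}\label{datum}
g_j:=X(\Ta\phi_j),\qquad k_j:=H\circ X(\Ta\Phi_j).
\end{equation}

\begin{proposition}\label{isdatum}
If $\phi$ is an approximate homomorphism, then \eqref{datum} is a gluing datum.
\end{proposition}

\begin{proof}
The identity $[\partial,k_j]=g_{j+1}-g_j$ follows from the formula for $[\partial,H]$. Let $P_j(S)=\phi_j(S)\cup\phi_{j+1}(S)$, and let $T_j(S)$ be the closed disked hull of
\begin{equation}\label{Tj}
\bigl(\opt{4P_j(S)}\cdot\opt{W_j(9S)^\infty}\cdot\opt{4P_j(S)}\bigr)\setminus\{1\}.
\end{equation}
Suppose for the moment that $T_j(S)$ is compact. We have $\|t_0\|=\|t_1\|=2$ and
\[
\omega_{\Phi_j}(a,b)=\sum_{\mu,\nu\in\{0,1\}}t_\mu t_\nu\otimes\bigl(\phi_{j+\mu}(ab)-\phi_{j+\mu}(a)\phi_{j+\nu}(b)\bigr).
\]
Hence $\Phi_j(S)\subset(V\otimes4P_j(S))^\heartsuit$ and
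\[
5\,\omega_{\Phi_j}(S,S)\subset(V\otimes80W_j(S))^\heartsuit\subset(V\otimes W_j(9S))^\heartsuit .
\]
Since $V\cdot V\subset V$, Lemma~\ref{linear} applies to $\Phi_j$ with the disk $(V\otimes T_j(S))^\heartsuit$. It also applies to $\phi_j$ with the disk $T_j(S)$. Together with Lemma~\ref{uniform}, this yields
\begin{equation}\label{est}
g_j(\Omega(S))\subset[36T_j(S)],\qquad k_j(\Omega(S))\subset[\rho(r)T'].
\end{equation}
Here $r$ is any upper bound for $\|36T_j(S)\|$, and $T'$ is formed from $36T_j(S)$ as in Lemma~\ref{uniform}.

Fix $S$. For large $j$ we have $\|S\|\le j$ and $\|W_j(18S)^\infty\|\le K_j$. Then the compact sets $W_j(9S)^\ell$ have norm at most $4^{-\ell}K_j$, so that $T_j(S)$ is compact. Moreover,
\[
\|36T_j(S)\|\le r_j:=36K_j\bigl(1+4j\|\phi_j\|+4j\|\phi_{j+1}\|\bigr)^2 .
\]
Thus $g_j$ is bounded on $S$, and (C2) holds with $R_j=\max(1,\rho(r_j))$.

For arbitrary $j$, choose $\lambda\in(0,1]$ with $\|W_j(9\lambda S)\|\le1/2$. Then $T_j(\lambda S)$ is compact. Now \eqref{est} for $\lambda S$ and \eqref{scale} give (C1) with $c=1/\lambda$.
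\end{proof}

We write $[\phi]\in\HA^0(A;B)$ for the class obtained from \eqref{datum} by the Gluing Theorem.

\begin{proposition}\label{natural}
\begin{itemize}
\item[\textup{(i)}] If $\phi$ is an approximate homomorphism and $\alpha\colon A'\to A$, $\beta\colon B\to B'$ are bounded homomorphisms of Banach algebras, then $[\beta\phi\alpha]=[\beta]\circ[\phi]\circ[\alpha]$.
\item[\textup{(ii)}] If $\phi_j$ converges pointwise to a homomorphism $\alpha$, then $[\phi]=[\alpha]$.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly, $\beta\phi\alpha$ is an approximate homomorphism. Since $H$ is natural, its gluing datum arises from that of $\phi$ by composing with $X(\TT\beta)$ and $X(\TT\alpha)$. These maps preserve degrees and therefore commute with the cut-offs. A common cut-off sequence gives (i).

For (ii), assume first that $\phi_j=\alpha$ for all $j$. Then $k_j=k_0$ is bounded on every $S$, and hence so is $\sum\chi_jk_j=w_J(k)+Jk_0$. Thus $F$ is homotopic to $g_0=X(\TT\alpha)$. In general, let $\psi_j=t_0\otimes\alpha+t_1\otimes\phi_j\colon A\to\AC(B)$. This sequence converges pointwise to the homomorphism $1\otimes\alpha$, so that $[\psi]$ is defined. By (i) and \eqref{ac}, we get $[\alpha]=[\ev_0]\circ[\psi]=[\ev_1]\circ[\psi]=[\phi]$.
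\end{proof}

\begin{theorem}[Approximation Theorem]\label{approx}
Let $\iota\colon A_0\to A$ be a bounded homomorphism of Banach algebras. Suppose that there is an approximate homomorphism $\phi\colon A\to A_0$ such that $\iota\phi_j\to\id_A$ and $\phi_j\iota\to\id_{A_0}$ pointwise. Then $[\iota]\in\HA^0(A_0;A)$ is invertible.
\end{theorem}

\begin{proof}
Proposition~\ref{natural} gives $[\iota]\circ[\phi]=[\iota\phi]=1$ and $[\phi]\circ[\iota]=[\phi\iota]=1$.
\end{proof}

\subsection{Continuous homotopies and compact operators}

\begin{theorem}[Homotopy Invariance]\label{homotopy}
Let $A$ and $B$ be Banach algebras and let $\alpha\colon A\to C([0,1];B)$ be a bounded homomorphism. Then $[\ev_0\alpha]=[\ev_1\alpha]$ in $\HA^0(A;B)$.
\end{theorem}

\begin{proof}
By \eqref{ac}, it suffices to show that the inclusion $\iota\colon\AC(B)\to C([0,1];B)$ has an invertible class. Let $\phi_j(f)$ be the piecewise linear function that agrees with $f$ at the multiples of $1/(j+1)$. Then $\iota\phi_j\to\id$ pointwise by uniform continuity. For $f\in\AC(B)$, the derivative of $\phi_j(f)$ is obtained by averaging $f'$ over the subintervals. So it converges to $f'$ in $L^1$, and $\phi_j\iota\to\id$ pointwise.

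Fix $S\subset C([0,1];B)$. For large $j$ we have $\|S\|\le j$, and all $w\in W_j(S)$ satisfy $\|w\|_\infty\le1/2$. Furthermore, $\|w'\|_1\le c_j$ with a constant $c_j$ that depends only on $j$. By the Leibniz rule, a product $x$ of $\ell$ such elements satisfies
\[
\|x\|_\infty+\|x'\|_1\le2^{-\ell}+\ell\,2^{1-\ell}c_j\le1+c_j .
\]
Hence $\phi$ is an approximate homomorphism, and Theorem~\ref{approx} applies.
\end{proof}

\begin{theorem}[Stability]\label{stable}
Let $B$ be a C*-algebra and let $\mathcal K=\mathcal K(\ell^2\N)$. The corner embedding of $B$ into the C*-tensor product $\mathcal K\otimes B$ is invertible in $\HA^0(B;\mathcal K\otimes B)$.
\end{theorem}

\begin{proof}
Let $M(B)=\ell^1(\N\times\N)\prot B$ be the Banach algebra of matrices $(b_{ik})$ with $\sum\|b_{ik}\|<\infty$. The corner embedding $B\to M(B)$ has an invertible class. This is the Stability Theorem of \cite[\S3.2.3]{M99} for the standard pairing $\ell^1\times\ell^1\to\C$.\footnote{In the proof given there, the path of multipliers should read $\cos(\pi t/2)+i\sin(\pi t/2)\,\vartheta$.}

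It remains to treat $\iota\colon M(B)\to\mathcal K\otimes B$. Let $\phi_j$ be the compression to the upper left $j\times j$ corner. Then $\iota\phi_j\to\id$ and $\phi_j\iota\to\id$ pointwise. For each $S$ and large $j$, the set $W_j(S)$ lies in the unit ball of the C*-algebra $M_{j+1}(B)$, and hence so does $W_j(S)^\infty$. This ball has norm at most $(j+1)^2$ in $M(B)$. So Theorem~\ref{approx} applies.
\end{proof}

\section{The Chern-Connes character in $\KK$-theory}

\begin{theorem}\label{character}
There is a unique additive functor $\ch$ from the Kasparov category of separable C*-algebras to the category with morphism groups $\HA^0(A;B)$ that maps the class of each $*$-homomorphism $\alpha$ to $[\alpha]$. It extends to natural maps
\[
\ch\colon\KK_*(A,B)\to\HA^*(A;B),\qquad *=0,1 .
\]
For $B=\C$ and a suitable normalisation in odd degree, this is the character of \textup{\cite[\S3.4]{M99}}.
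\end{theorem}

\begin{proof}
Higson's theorem \cite{H87} says that a functor from separable C*-algebras to an additive category factors uniquely through $\KK$ if it is homotopy invariant, stable and split exact. The first two properties are Theorems \ref{homotopy} and~\ref{stable}. The third follows from the bivariant Excision Theorem of \cite[\S3.3]{M99}, which applies to every extension with a bounded linear section.

The cone extension of $B$ has such a section, and the cone is contractible. Hence its boundary class yields an invertible element of $\HA^1(C_0(\R)\otimes B;B)$. We use this element and the isomorphism $\KK_1(A,B)\cong\KK_0(A,C_0(\R)\otimes B)$ to define $\ch$ in odd degree.

Each class in $\KK_0$ is a product of classes of $*$-homomorphisms and inverses of such classes \cite{Cu87}. So a transformation $K^0(A)\to\HA^0(A)$ that is natural for $*$-homomorphisms is natural for all of $\KK_0$. It is therefore determined by its value on the generator of $K^0(\C)$. Meyer's character is compatible with the index pairing, so that this value is $1\in\HA^0(\C)=\C$, as it is for $\ch$. In odd degree, the same argument with $C_0(\R)$ instead of $\C$ shows that the two characters differ by a non-zero constant.
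\end{proof}

By uniqueness, the composite functor $\KK_0\to\HA^0\to\HL^0$ is the character of \cite{P03}.

\section{Comparison with local cyclic cohomology}

We recall the description of $\HL$ for Banach algebras with the precompact bornology; see \cite[Chapter~2]{M07} and \cite{M02,V07}. A bounded chain map is a \emph{local equivalence} iff it induces an isomorphism on the homology of $\Hom(Y,-)$ for every complex $Y$ of Banach spaces. The group $\HL^*(A;B)$ consists of the morphisms $X(\TT A)\to X(\TT B)$ after local equivalences have been inverted.

Let $P$ be the mapping telescope of a sequence of Banach complexes. Then $\Hom(P,-)$ turns local equivalences into quasi-isomorphisms. Hence a local equivalence $P\to X(\TT A)$ identifies $\HL^*(A;B)$ with the homology of $\Hom(P,X(\TT B))$.

\begin{theorem}[Comparison Theorem]\label{compare}
Let $A$ be a Banach algebra whose identity map is the pointwise limit of a sequence of compact operators. Then the natural map $\HA^*(A;B)\to\HL^*(A;B)$ is an isomorphism for every Banach algebra $B$.
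\end{theorem}

The hypothesis holds if $A$ is separable and has the bounded approximation property. For the proof, we first replace $X(\TT A)$ by a telescope; this step is close to Puschnigg's approximation results in \cite{P03}. Then we glue maps that are defined on the telescope.

Let $C=X(\TT A)$ and $D=X(\TT B)$. We treat even classes. Odd classes are handled by reversing the parity of $D$, which does not affect Section~\ref{sec:cut}.

\subsection{A countable model}

Let $\phi_j\colon A\to A$ be compact operators that converge pointwise to the identity. Let $(g,k)$ be the gluing datum \eqref{datum} and let $F$ be the glued map. By Proposition~\ref{natural}, $F$ is homotopic to $\id_C$.

Let $U_j\subset A$ be the ball of radius $j+1$. The sets $P_j(U_j)$ and $W_j(9U_j)$ are precompact. Consider the disks $S$ with
\begin{equation}\label{good}
\|S\|\le j+1,\qquad\|W_j(9S)\|\le1/2 .
\end{equation}
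For all of them, the set \eqref{Tj} lies in one compact set. Indeed, we may replace $P_j(S)$ by $P_j(U_j)$ and $W_j(9S)$ by the part of $W_j(9U_j)$ of norm at most $1/2$. By \eqref{est}, there is a compact disk $T_j$, \emph{independent of $S$}, such that \eqref{good} implies
\begin{equation}\label{fixed}
g_j(\Omega(S))\cup k_j(\Omega(S))\subset[T_j].
\end{equation}
Every $S$ satisfies \eqref{good} for all large $j$, and for any given $j$ after rescaling.

Let $C_S\subset C$ be the Banach subcomplex spanned by the disk $[S]+\partial[S]$. Each small subset of $C$ is bounded in some $C_S$. Choose $S'$ with $[S]+\partial[S]\subset[S']$. For $x\in[S']$ we have $Q_Nx\in2^{-N}[2S']$. So an operator $u$ that is bounded on $2S'$ defines a bounded map $x\mapsto\sum_Nu(Q_Nx)$ on $C_S$. Identities that involve $\partial$ pass to the limit if the operators are bounded on a suitable larger disk.

Consequently, for each $S$ there is an index $J(S)$ such that, for all $j\ge J(S)$, the operators $g_j$ and $k_j$ define bounded maps $C_S\to C_{T_j}$ and $w_j(k)$ defines a bounded map $C_S\to C$. By \eqref{Fw} and $F\simeq\id$, the map $g_{J(S)}$ is homotopic to the inclusion as a map $C_S\to C_{S^\sharp}$, for some compact disk $S^\sharp\supset S$.

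Choose compact disks $S_i$ inductively with $S_i\supset T_i$ and $S_{i+1}\supset S_i^\sharp$, and let $C_i:=C_{S_i}$. Let $P$ be the telescope of the inclusions $C_0\to C_1\to\cdots$. It is the direct sum of the ranges of even maps $e_i\colon C_i\to P$ and odd maps $c_i\colon C_i\to P$, with
\[
[\partial,e_i]=0,\qquad[\partial,c_i]=e_{i+1}|_{C_i}-e_i .
\]
Define a chain map $\pi\colon P\to C$ by letting $\pi e_i$ be the inclusion and $\pi c_i=0$.

\begin{lemma}
The map $\pi$ is a local equivalence.
\end{lemma}

\begin{proof}
Let $Y$ be a Banach complex. We must show that the map
\[
\varinjlim_iH_*\Hom(Y,C_i)\to\varinjlim_SH_*\Hom(Y,C_S)
\]
is bijective. A chain map $y\colon Y\to C_S$ is homotopic in $C$ to $g_{J(S)}y$, which has values in $C_{J(S)}$. This proves surjectivity.

Suppose that $y\colon Y\to C_i$ is null-homotopic in some $C_S$. For large $j$, the map $g_jy$ is then null-homotopic in $C_j$. The operators $k_l$ with $J(S_i)\le l<j$ give a homotopy from $g_jy$ to $g_{J(S_i)}y$ in $C_j$. Finally, $g_{J(S_i)}y$ is homotopic to $y$ in $C_{i+1}$. This proves injectivity.
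\end{proof}

\subsection{Proof of the Comparison Theorem}

We have to show that composition with $\pi$ is bijective on homotopy classes of chain maps into $D$. By \eqref{fixed} and rescaling, $g_j$ and $k_j$ map each $\Omega^NA$ boundedly into $C_j$. So we may define maps $\Omega A\to P$ by
\[
\hat g_j:=e_jg_j,\qquad\hat k_j:=e_{j+1}k_j+c_jg_j .
\]
They satisfy $[\partial,\hat k_j]=\hat g_{j+1}-\hat g_j$, $\pi\hat g_j=g_j$ and $\pi\hat k_j=k_j$.

Let $u\colon P\to D$ be any bounded linear map. For each $j$, it maps the set $e_{j+1}[T_j]+c_j[T_j]$ into $[T_j']$ for some compact disk $T_j'\subset B$. Hence \eqref{fixed} shows that the sequence $u\hat k$ is controlled, with $R_j=\max(1,\|T_j'\|)$. The estimate in (C2) is valid whenever \eqref{good} holds, a condition that does not involve $u$.

\medskip\noindent\textbf{Surjectivity.}
For a chain map $f\colon P\to D$, let $F_f\colon C\to D$ be obtained by gluing $(f\hat g,f\hat k)$. By Lemma~\ref{cut}, we can choose increasing indices $J_i\ge J(S_i)$, independent of $f$, such that $w_{J_i}(f\hat k)$ is a bounded map on $C_i$ and \eqref{Fw} holds on $C_i$ for $J=J_i$. Define a chain map $\gamma\colon P\to P$ and an odd map $v\colon P\to D$ by
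\[
\gamma e_i=\hat g_{J_i},\qquad\gamma c_i=\sum_{J_i\le j<J_{i+1}}\hat k_j,\qquad
ve_i=w_{J_i}(f\hat k),\qquad vc_i=0 .
\]
Then \eqref{Fw} and \eqref{w} give
\[
[\partial,v]\,e_i=F_f-f\hat g_{J_i},\qquad
[\partial,v]\,c_i=w_{J_{i+1}}(f\hat k)-w_{J_i}(f\hat k)=-f\gamma c_i .
\]
That is, $[\partial,v]=F_f\pi-f\gamma$.

Apply this first to $B=A$ and $f=\pi$. Since $F_\pi\simeq F\simeq\id_C$, we get $\pi\simeq\pi\gamma$. As $\pi$ is a local equivalence and $P$ is a telescope, it follows that $\gamma\simeq\id_P$. Therefore $F_f\pi\simeq f$ for every $f$.

\medskip\noindent\textbf{Injectivity.}
Let $f\colon C\to D$ be a chain map with $f\pi=[\partial,u]$. Put $v_j=u\hat g_j$ and $y_j=u\hat k_j$. The sequence $y$ is controlled, and
\[
[\partial,v_j]=fg_j,\qquad[\partial,y_j]=fk_j-(v_{j+1}-v_j).
\]
Choose a common cut-off sequence for $k$ and $y$, and let
\[
z:=v_0+f\circ\sum_j\chi_jk_j-\Bigl[\partial,\sum_j\chi_jy_j\Bigr].
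\]
Then $[\partial,z]=fF$. For every $J$ we have
\[
z=v_J+f\circ w_J(k)-[\partial,w_J(y)].
\]
Given $S$, all three terms are bounded on $S$ for large $J$. Hence $z$ is bounded, and $f\simeq fF\simeq0$. This finishes the proof of Theorem~\ref{compare}.\qed

\begin{corollary}
Let $A$ be a separable C*-algebra that is $\KK$-equivalent to a separable nuclear C*-algebra. Then $\HA^*(A;B)\cong\HL^*(A;B)$ for every Banach algebra $B$. If $A$ and $B$ are separable C*-algebras that satisfy the Universal Coefficient Theorem, then
\[
\HA^*(A;B)\cong\Hom_\C\bigl(K_*(A)\otimes\C,\;K_*(B)\otimes\C\bigr)
\]
as graded vector spaces.
\end{corollary}

\begin{proof}
A $\KK$-equivalence is invertible in $\HA$ by Theorem~\ref{character}, and hence in $\HL$. Nuclear C*-algebras have the metric approximation property. So the first claim follows from Theorem~\ref{compare}. An algebra that satisfies the Universal Coefficient Theorem is $\KK$-equivalent to a commutative one, and the stated formula for $\HL$ is \cite[Theorem~4.1]{M02}.
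\end{proof}

For a compact Lie group $G$ with representation ring $R(G)$, we obtain $\HA^0(C^*G)\cong\Hom(R(G),\C)$ and $\HA^1(C^*G)=0$. This computation was left open in \cite{M02}.

\section{Excision without linear sections}
\label{sec:exc}

In this section Banach algebras carry the \emph{bounded} bornology, so that $\HA^*(A)$ is the entire cyclic cohomology $\HE^*(A)$ \cite[\S3.2.6]{M99}. Let
\[
K\rightarrowtail E\overset{p}{\twoheadrightarrow}Q
\]
be an extension of Banach algebras. It is \emph{pure} iff there is a constant $\lambda$ such that every finite-dimensional subspace $L\subset Q$ has a linear lifting $s_L\colon L\to E$ of norm at most $\lambda$. Equivalently, the dual sequence of Banach spaces splits; see \cite{K84}. Every extension of C*-algebras is pure because $E^{**}\cong K^{**}\oplus Q^{**}$.

\subsection{Pure extensions}

\begin{theorem}[Excision Theorem]\label{pure}
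A pure extension of Banach algebras gives rise to a natural six term exact sequence
\[
\begin{array}{ccccc}
\HE^0(Q)&\longrightarrow&\HE^0(E)&\longrightarrow&\HE^0(K)\\
\uparrow&&&&\downarrow\\
\HE^1(K)&\longleftarrow&\HE^1(E)&\longleftarrow&\HE^1(Q),
\end{array}
\]
and to the corresponding sequences in $\HP^*$ and $\HP_*$.
\end{theorem}

\begin{proof}
Let $\mathcal C(A)$ be the complex of bounded linear functionals on $X(\TT A)$. Its elements are the families $\psi$ of multilinear forms that are bounded on $\Omega(U)$ for every ball $U\subset A$. The map $p^*\colon\mathcal C(Q)\to\mathcal C(E)$ is injective. So it suffices to prove that restriction
\begin{equation}\label{res}
\mathcal C(E)/\mathcal C(Q)\longrightarrow\mathcal C(K)
\end{equation}
is a quasi-isomorphism. For an extension with a bounded linear section this is proved in \cite[\S3.3]{M99}. We exhibit \eqref{res} as a retract of such a case.

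Choose an ultrafilter $\mathcal U$ that refines the order filter on the set of finite-dimensional subspaces $L\subset Q$. We regard any Banach algebra $A$ as a subalgebra of its ultrapower $A_{\mathcal U}$. By the Open Mapping Theorem, $p_{\mathcal U}\colon E_{\mathcal U}\to Q_{\mathcal U}$ is surjective with kernel $K_{\mathcal U}$. Let $E'=p_{\mathcal U}^{-1}(Q)$, so that $E\subset E'$. The extension
\[
K_{\mathcal U}\rightarrowtail E'\twoheadrightarrow Q
\]
has the bounded linear section $q\mapsto(s_L(q))_L$, where we put $s_L(q)=0$ for $q\notin L$.

For $\psi\in\mathcal C(A)$ and $x_i=(x_i^L)_L\in A_{\mathcal U}$, define
\[
\psi_{\mathcal U}(\opt{x_0}\,dx_1\dots dx_N):=\lim_{\mathcal U}\psi(\opt{x_0^L}\,dx_1^L\dots dx_N^L).
\]
This preserves the bounds on balls. The boundary of a monomial is a finite sum of monomials whose entries are products of the original entries. Hence $\psi\mapsto\psi_{\mathcal U}$ is a natural chain map $\mathcal C(A)\to\mathcal C(A_{\mathcal U})$, and $\psi_{\mathcal U}$ restricts to $\psi$ on $A$. For $\psi\in\mathcal C(Q)$, the restriction of $(p^*\psi)_{\mathcal U}$ to $E'$ is the pull-back of $\psi$. Thus we get a commutative diagram
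\[
\begin{array}{ccccc}
\mathcal C(E)/\mathcal C(Q)&\longrightarrow&\mathcal C(E')/\mathcal C(Q)&\longrightarrow&\mathcal C(E)/\mathcal C(Q)\\
\downarrow&&\downarrow&&\downarrow\\
\mathcal C(K)&\longrightarrow&\mathcal C(K_{\mathcal U})&\longrightarrow&\mathcal C(K)
\end{array}
\]
in which both rows compose to the identity. The middle vertical map is a quasi-isomorphism, and hence so is \eqref{res}.

For $\HP^*$ we use the same argument with cochains of finite support and the periodic Excision Theorem \cite[\S4.2]{M99}. For $\HP_*$, consider the cone of the chain map
\[
\prod_N\Omega^NK\longrightarrow\ker\Bigl(\prod_N\Omega^NE\to\prod_N\Omega^NQ\Bigr).
\]
This is a complex of Fr\'echet spaces, and we have just shown that its dual is exact. By the Closed Range Theorem and the Hahn--Banach Theorem, it is exact itself.
\end{proof}

\subsection{A counterexample}

The following example is based on Schwartz's observation that the sphere in $\R^3$ is not a set of spectral synthesis \cite{S48}.

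\begin{theorem}
There is an extension $K\rightarrowtail E\twoheadrightarrow Q$ of separable commutative Banach algebras with $K\cdot K=0$ for which
\[
\HE^0(Q)\longrightarrow\HE^0(E)\longrightarrow\HE^0(K)
\]
is not exact. The same holds for $\HP^0$.
\end{theorem}

\begin{proof}
Let $\mathcal A\cong\ell^1(\Z^3)$ be the algebra of absolutely convergent Fourier series on $\R^3/(2\pi\Z)^3$. Let $\Sigma$ be the unit sphere, with surface measure $\sigma$. For smooth $f$ put $\tau(f)=\int_\Sigma\partial_1f\,d\sigma$. For $n\in\Z^3\setminus\{0\}$ we have
\[
\tau(e^{in\cdot x})=4\pi i\,n_1\frac{\sin|n|}{|n|} .
\]
These numbers are bounded, so $\tau$ extends to a bounded functional on $\mathcal A$.

Let $J\subset\mathcal A$ be the closure of the set of smooth functions that vanish on $\Sigma$, and let $J_2$ be the closed linear span of $J\cdot J$. Both are ideals. The Leibniz rule gives $\tau(J_2)=0$. If $f$ is smooth and equals $x_1(|x|^2-1)$ near $\Sigma$, then $f\in J$ and $\tau(f)=2\int_\Sigma x_1^2\,d\sigma\ne0$. Put
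\[
K=J/J_2,\qquad E=\mathcal A/J_2,\qquad Q=\mathcal A/J .
\]
Then $\tau$ is a bounded trace on $E$ that does not vanish on $K$.

The algebras $E$ and $Q$ are amenable, being quotients of $\ell^1(\Z^3)$. For an amenable Banach algebra, the natural maps from the space of bounded traces to $\HP^0$ and $\HE^0$ are bijective; this is Khalkhali's theorem \cite{Kh94}, see also \cite[\S3.4]{M99}. Hence the class of $\tau$ does not come from $Q$ in either theory. On the other hand, $K$ has zero multiplication, so that $x\mapsto tx$ is a smooth contraction of $K$. Thus $\HE^0(K)=\HP^0(K)=0$.
\end{proof}

\appendix
\section{Some computations in $X(\TT A)$}
\label{app}

\subsection{Proof of Lemma~\ref{linear}}

The algebra $\Ta A$ consists of the even forms with the Fedosov product $x\odot y=xy-dx\,dy$. Since $da\,db=ab-a\odot b$, the homomorphism $\Ta\phi$ maps $\opt{a_0}\,da_1\dots da_{2n}$ to
\[
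\opt{\phi(a_0)}\odot\bigl(\tfrac15w_1+dx_1\,dx_1'\bigr)\odot\dots\odot\bigl(\tfrac15w_n+dx_n\,dx_n'\bigr),
\]
where $w_i=5\,\omega_\phi(a_{2i-1},a_{2i})$, $x_i=\phi(a_{2i-1})$ and $x_i'=\phi(a_{2i})$. Let all $a_i$ lie in $S$. We expand this product from right to left.

Call a monomial $y\,\eta$ \emph{admissible} iff $y\in\opt{W^\infty}\cdot\opt{\phi(S)}$ and $\eta=dy_1\dots dy_{2m}$ with $m\ge0$ and all $y_i\in T$. With the convention $d1=0$, we have
\begin{align*}
w\odot y\,\eta&=wy\,\eta-dw\,dy\,\eta,\\
dx\,dx'\odot y\,\eta&=dx\,d(x'y)\,\eta-d(xx')\,dy\,\eta+x\,dx'\,dy\,\eta .
\end{align*}
If $y\,\eta$ is admissible, $w\in W$ and $x,x'\in\phi(S)$, then all five monomials on the right are admissible or zero. The last multiplication, by $\phi(a_0)$, turns an admissible monomial into at most two monomials in $\Omega(T)$.

So we obtain at most $2\cdot5^n$ monomials in $\Omega(T)$. One that involves $p$ of the factors $w_i$ has coefficient $\pm5^{-p}$ and degree $2m\ge2(n-p)$. The absolute values of the coefficients in degree $2m$ therefore add up to at most $2\cdot5^n\cdot5^{m-n}\le3^{2m+1}$.

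On odd forms we have $X(\Ta\phi)(\xi\,da)=\Ta\phi(\xi)\,d\phi(a)$ for even $\xi$, so the same bound applies. Thus the component of degree $M$ of any element of $X(\Ta\phi)(\Omega(S))$ lies in $3^{M+1}\Omega^M(T)^\heartsuit$. A monomial of degree $M$ has at least $(M+1)/2$ entries, whence $6^{M+1}\Omega^M(T)\subset\Omega^M(36T)$. So this component lies in $2^{-M-1}[36T]$. Summing over $M$ proves the lemma.\qed

\subsection{Proof of Lemma~\ref{uniform}}

The sets $(T/2r)^\ell$ are compact and have norm at most $2^{-\ell}$. Hence $T'$ is compact and $\|T'\|\le1$.

Let $\Lambda$ be the $\ell^1$-algebra of the free semigroup on $x_0,x_1,\dots$, with unit ball $U$ and with the bounded bornology. Since $H$ is bounded for $\Lambda$, there is $\rho(r)$ with
\[
H\bigl(\Omega(V\otimes2rU)\bigr)\subset[\rho(r)U].
\]
Consider a monomial over $B_I$ with entries $f_i\otimes b_i$, where $f_i\in V$ and $b_i\in T$. Define a homomorphism $\theta\colon\Lambda\to B$ by $\theta(x_i)=b_i/2r$ for the indices that occur and $\theta(x_i)=0$ otherwise. Then $\theta(U)\subset T'$. In particular, $\theta$ is bounded for the precompact bornology on $B$.

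Our monomial is the image under $\id\otimes\theta$ of the monomial with entries $f_i\otimes2rx_i$. As $H$ is natural, it maps our monomial into $[\rho(r)T']$. The lemma follows because $[(V\otimes T)^\heartsuit]=\Omega(V\otimes T)^\heartsuit$.\qed

\end{document}
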